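# Analyticity of the Density of States in a Gaussian Random Potential for Effective Dimension 4−ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Schrödinger equation with kinetic energy $|p|^\alpha$ and a Gaussian white-noise potential is considered for $d<2\alpha$, that is, in effective dimension $2d/\alpha=4-\epsilon$. We prove that, after one shift of the energy, the density of states converges as the cutoff is removed. The limit does not depend on the cutoff profile and is analytic at every real energy. No expansion in $\epsilon$ or in the disorder is made. The result covers arbitrarily small $\epsilon$ as well as the ordinary three-dimensional equation. The exact exponent of the fluctuation tail is also obtained.

PACS numbers: 03.65.-w, 11.10.Gh, 71.23.An

The Anderson transition is expected to leave no trace in the average density of states [1]. For a white-noise potential this is hard to verify. The perturbation series has ultraviolet divergences, and the renormalized coupling runs into a spurious pole near the band edge. Suslov [2] resummed the series for $d=4-\epsilon$, combining parquet terms with large-order asymptotics, and found that the pole leaves the real axis. That calculation is asymptotic in $\epsilon$ and does not bound the omitted terms. Here the existence of the continuum limit and the absence of real singularities are proved at fixed $\epsilon$.

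To give small $\epsilon$ a meaning outside perturbation theory, we take
$$H=T+V,\qquad T=(-\Delta)^{\alpha/2},\qquad V=W\rho_\Lambda*\xi,\qquad \epsilon=4-2d/\alpha>0\tag{1}$$
on $L^2(\mathbb R^d)$, with $0<\alpha\le2$. Here $\xi$ is unit white noise, $W>0$, and $\rho_\Lambda(x)=\Lambda^d\rho(\Lambda x)$, where $\rho\in C_c^\infty$ is even, nonnegative and of unit integral. The free density of states is proportional to $E^{1-\epsilon/2}$ and the dimensionless coupling is $W^2|E|^{-\epsilon/2}$, as in Ref. 2. For $\alpha=2$ one has literally $d=4-\epsilon$, while $\alpha\downarrow d/2$ gives $\epsilon\downarrow0$.

The case $d=1$, $\alpha=2$ is exactly solvable [3]. In higher dimensions the density of states is known to be locally bounded for a class of regular Gaussian potentials [4]. Smoothness or analyticity has been obtained at strong disorder, in the localized regime, and for Cauchy disorder [5]. White-noise operators with $\alpha=2$, $d=2,3$ were constructed in Refs. 6. Matsuda and van Zuijlen [7] constructed the integrated density of states for the Laplacian with subcritical noise. Using Ref. 8, they also obtained the white-noise tail exponent predicted in Refs. 9. Fractional operators in the full subcritical range were recently constructed in Ref. 10. These constructions do not give analyticity in the energy.

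Let $N_\Lambda(E)=\mathbb E\,\mathrm{Tr}[1_{C_0}1_{(-\infty,E]}(H)1_{C_0}]$, where $C_j=j+[-\frac12,\frac12)^d$, and let $\nu_\Lambda=N_\Lambda'$. Put $\Gamma=W^{4/\epsilon}$ and introduce the instanton action
$$S=\inf\{\tfrac12\|f\|_2^2:\ \inf\operatorname{spec}(T-f)\le-1\}.\tag{2}$$
It is positive because $H^{\alpha/2}\subset L^4$.

**Theorem.** *For all sufficiently large $\Lambda$, the equation $N_\Lambda(E_c)=\Gamma^{d/\alpha}$ has a unique solution $E_c=E_c(\Lambda)$, and the following hold.*

*(a) Every real $E$ is the center of a disc, independent of $\Lambda$, in which $\nu_\Lambda(E_c+z)$ is holomorphic and bounded uniformly in $\Lambda$. The same holds in operator norm for the average Green function $\mathbb E(H-E_c-z)^{-1}$, continued from $\operatorname{Im}z>0$.*

*(b) Locally uniformly in a complex neighborhood of the real axis,*
$$\lim_{\Lambda\to\infty}\nu_\Lambda(E_c+z)=\nu(z)=\Gamma^{1-\epsilon/2}\,\Phi(z/\Gamma),\tag{3}$$
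*where the analytic function $\Phi$ depends only on $d$ and $\alpha$.*

*(c) As $E\to-\infty$,*
$$\ln\int_{-\infty}^E\nu(E')\,dE'=-(S+o(1))\,|E|^{\epsilon/2}/W^2.\tag{4}$$

The proof first controls short distances through the logarithm of a local ground state. The exponential substitution is familiar from Refs. 6 and 7. Estimating a renormalized quantity by its derivative in the noise is the idea of Refs. 11. We apply it to the exact ground state, using Meyers' perturbation argument and the Maurey–Pisier rotation [12]. Analyticity then comes from a positive commutator and a complex deformation [13] acting on the noise. Commutator methods on the probability space were developed for weak disorder by Duerinckx and Shirley [14]. Our conjugate operator is different and rests on a rigidity property going back to Löwner [15]. Gaussian concentration, isoperimetry and the Cameron–Martin formula are used in their standard forms [16]. Constants $C,c$ never depend on $\Lambda$.

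We begin with three elementary facts. First, a change of the length unit by $\ell$ replaces $(W,\Lambda,E)$ by $(W\ell^{\alpha-d/2},\Lambda\ell,E\ell^\alpha)$. The theorem is covariant under this change, so $W$ may be taken as small as we wish. We then take $\Lambda$ so large that $\operatorname{supp}\rho_\Lambda\subset C_0$.

Second, for $\alpha<2$ the kinetic form is
$$\mathcal E(\psi)=\tfrac12\iint J(x-y)|\psi(x)-\psi(y)|^2,\qquad J(x)=\mathrm{const}\,|x|^{-d-\alpha}.\tag{5}$$
Expanding the square gives, for real $\chi\in C_c^\infty$,
$$\langle\chi\psi,H\chi\psi\rangle\le\operatorname{Re}\langle\chi^2\psi,H\psi\rangle+\int\kappa_\chi|\psi|^2,\qquad \kappa_\chi(x)=\tfrac12\int J(x-y)(\chi(x)-\chi(y))^2dy.\tag{6}$$
For $\alpha=2$ read $\mathcal E=\int|\nabla\psi|^2$ and $\kappa_\chi=|\nabla\chi|^2$. On a torus $J$ is periodized. If the support of $\psi$ is at distance $w$ from its periodic copies, the torus and whole-space forms differ by at most $Cw^{-\alpha}\|\psi\|^2$.

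Third, $C_c^\infty$ is almost surely a core for $H$. Indeed, let $f\in C_c^\infty$ and $\psi_R=(T+V1_{|x|\le R}\pm i)^{-1}f$. Then $\mathcal E(\psi_R)=O(\sqrt{\ln R})$. For a smooth cutoff $\chi_R$ at scale $R$ supported in $|x|\le R$,
$$\|[T,\chi_R]\psi_R\|\le CR^{-\alpha/2}\big(\|\psi_R\|+\mathcal E(\psi_R)^{1/2}\big)\to0.$$
Hence $(H\pm i)\chi_R\psi_R\to f$.

Consider now a fixed torus with a smooth potential $v$. The ground state of $T+v$ is simple, smooth and positive. Write it as $\mathrm e^h$ with $\int h=0$, and call its energy $e$. Let $\mathcal E_h$ be the form (5) with the extra weight $\mathrm e^{h(x)+h(y)}$ (the weight is $\mathrm e^{2h}$ for $\alpha=2$). Then
$$\langle \mathrm e^h\varphi,(T+v-e)\mathrm e^h\varphi\rangle=\mathcal E_h(\varphi).$$
Differentiating the eigenvalue equation in a direction $\dot v=f$ gives, for all test functions $\varphi$,
$$\mathcal E_h(\varphi,\dot h)=-\int \mathrm e^{2h}(f-\dot e)\varphi,\qquad \dot e=\frac{\int \mathrm e^{2h}f}{\int \mathrm e^{2h}}.\tag{7}$$
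Denote the solution by $(\dot h,\dot e)=\mathcal L(h)f$.

Since $d<2\alpha$, we can choose $2<r<\infty$ with $(d-\alpha)/2<d/r<\alpha/2$, and then
$$0<\sigma<\beta<\beta'=\alpha/2-d/r,\qquad \sigma<d/r-(d-\alpha)/2.$$
Let $r'$ be the conjugate exponent. Let $\mathcal W^r$ be the mean-zero Sobolev–Slobodeckij space of order $\alpha/2$ and exponent $r$. It is standard [17] that $\mathcal W^r\subset C^{\beta'}$, that $\mathcal W^{r'}\subset H^\sigma$, and that $T:\mathcal W^r\to(\mathcal W^{r'})^*$ is an isomorphism. Also, multiplication by a $C^\beta$ function is bounded on $H^{\pm\sigma}$.

By Hölder's inequality, $\mathcal E_h-\mathcal E_{h'}$ has norm at most $C\|h-h'\|_\infty$ on $\mathcal W^{r'}\times\mathcal W^r$ when $|h|,|h'|\le1$. Thus for small $h$, Eq. (7) is solved by a Neumann series. Fix a sufficiently small $\delta>0$, on which constants may depend. For $\|h\|_\beta,\|h'\|_\beta\le\delta$ we obtain
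$$\|\mathcal L(h)f\|_{\beta'}\le C\|f\|_{H^{-\sigma}},\qquad \|(\mathcal L(h)-\mathcal L(h'))f\|_{\beta'}\le C\|h-h'\|_\beta\|f\|_{H^{-\sigma}}.\tag{8}$$
Here $\|\cdot\|_\beta$ is the Hölder norm, and the norm of a pair is the sum of the norms.

Let $v=m(-i\nabla)\xi$, where $m$ is real, even and rapidly decreasing, and put $|m|=\sup_p|m(p)|(1+|p|)^{-\sigma}$. With $e_*$ a median of $e$, define
$$F(v)=\min\{1,(\|h\|_\beta+|e-e_*|)/\delta\}.\tag{9}$$
Along any segment of potentials, (8) applies wherever $F<1$. Therefore $F$ is globally Lipschitz in the $H^{-\sigma}$ norm. Under $L^2$ shifts of $\xi$, its Lipschitz constant is $C|m|$.

**Lemma 1.** *For small $|m|$,*
$$\mathbb EF\le C|m|,\qquad \mathbb P(F\ge\tfrac12)\le \mathrm e^{-c/|m|^2}.\tag{10}$$

*Proof.* Let $\xi_t=\xi\cos t+\tilde\xi\sin t$, with $\tilde\xi$ an independent copy of $\xi$. For a Banach-valued function $U$ of the noise, Jensen's inequality gives
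$$\mathbb E\|U-\mathbb EU\|\le\int_0^{\pi/2}\mathbb E\Big\|\frac{d}{dt}U(\xi_t)\Big\|\,dt.\tag{11}$$
The fields $\xi_t$ and $\dot\xi_t$ are independent white noises. Given $\xi_t$ with $\|h\|_\beta\le\delta$, the field $\mathcal L(h)\dot v_t$ is Gaussian. By (8), its values have standard deviation at most $C|m|$ and its increments at most $C|m||x-y|^{\beta'}$. By Kolmogorov's criterion, its expected $C^\beta$ norm is at most $C|m|$.

Take $F_0=\min\{1,\|h\|_\beta/\delta\}$ and $U=(1-F_0)h$. This field is stationary and has zero integral, so $\mathbb EU=0$. Since $\|U\|_\beta=\delta F_0(1-F_0)$, Eq. (11) yields $\mathbb E[F_0(1-F_0)]\le C|m|$. Also $\operatorname{Var}F_0\le C|m|^2$. Adding these bounds,
$$\mathbb EF_0\,(1-\mathbb EF_0)\le C|m|.$$
Replace $m$ by $sm$, $0\le s\le1$. Then $\mathbb EF_0$ is continuous in $s$ and vanishes at $s=0$. It cannot reach $1/2$, so $\mathbb EF_0\le C|m|$.

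Define $F_\pm$ by (9) with $(e-e_*)_\pm$ in place of $|e-e_*|$. Each $F_\pm-F_0$ has variance at most $C|m|^2$ and vanishes with probability at least $1/2$. Its mean is therefore at most $C|m|$. The two differences add up to $F-F_0$, which proves the first bound. The second follows by concentration. ∎

**Lemma 2.** *Let two multipliers with small $|m|,|m'|$ act on the same noise, and let $\mathcal G=\{\max(F,F')<\frac12\}$. There is a nonrandom $s$ such that*
$$\mathbb E\big[1_{\mathcal G}(\|h-h'\|_\beta+|e-e'-s|)\big]\le C\big(|m-m'|+\mathbb P(\mathcal G^c)\big).\tag{12}$$

*Proof.* Put $\zeta=\min\{1,2-2\max(F,F')\}$ and $U=\zeta\cdot(h-h',\,e-e_*-e'+e'_*)$. By (8), (11) and Kolmogorov's criterion,
$$\mathbb E\|U-\mathbb EU\|_\beta\le C\big(|m-m'|+|m|\,\mathbb E[\zeta\|h-h'\|_\beta]+\mathbb P(\mathcal G^c)\big).$$
The last term comes from differentiating $\zeta$. The first component of $\mathbb EU$ vanishes by stationarity, so the middle term is absorbed on the left. Restricting to $\mathcal G$, where $\zeta=1$, gives (12). ∎

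We pass to the infinite system. Let $n_L(E)$ count the eigenvalues below $E$ of the form of $H$ on functions supported in a cube of side $L$. For $1\le w\le L/4$ one has the bracketing inequalities
$$\frac{\mathbb E\,n_L(E-Cw^{-\alpha})}{(L+w)^d}\le N_\Lambda(E)\le\frac{\mathbb E\,n_L(E+Cw^{-\alpha})}{(L-w)^d}.\tag{13}$$
To see this, recall that $N_\Lambda$ is the dimension per unit volume of a spectral subspace. Such a dimension cannot decrease under a bounded injective map covariant under a lattice of translations, by polar decomposition and cyclicity of the trace per unit volume.

For the upper bound, take a partition $\sum\chi_j^2=1$ of period $L-w$, subordinate to cubes of side $L$, with $\sum\kappa_{\chi_j}\le Cw^{-\alpha}$. Let $\psi$ have bounded spectral support below $E$. By (6), $\psi$ vanishes if every $\chi_j\psi$ is orthogonal to the eigenfunctions of its cube below $E+2Cw^{-\alpha}$.

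For the lower bound, take maximal smooth trial spaces in cubes separated by gaps $w$. Hopping between cubes changes the form by at most $Cw^{-\alpha}$, so the spectral projection is injective on their direct sum. To stay in the domain of $H$, first omit cubes where $|V|$ or the $H^2$ norm on the trial space exceeds a large bound, and then let that bound grow.

Let $Q=(-2,2)^d$, and make a torus from the noise in $B=[-\frac52,\frac52)^d$. The torus potential equals $V$ on $Q$, and $|m|\le W$. From now on energies are measured from the corresponding $e_*$. Let $\mathcal A$ be the set of noises with $F<1$. By Lemma 1, $\mathbb P(\mathcal A)\ge3/4$. If $\xi=\xi'+f$ with $\xi'\in\mathcal A$ and $h=h(\xi')$, then for $\varphi\in C_c^\infty(Q)$
$$\langle \mathrm e^h\varphi,H\mathrm e^h\varphi\rangle=\mathcal E_h(\varphi)+W\!\int(\rho_\Lambda*f)\,\mathrm e^{2h}|\varphi|^2+O(\|\varphi\|^2),\qquad |h|\le\delta.\tag{14}$$

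Let $\varrho$ be the infimum of $\|f\|_2$ over such decompositions. Isoperimetry gives $\mathbb P(\varrho>t)\le \mathrm e^{-t^2/2}$. Rescaling (2) gives $T-|f|\ge-(\|f\|_2^2/2S)^{2/\epsilon}$. Use this in (14), first with half of the kinetic energy and then with all of it:
$$n_4(E)\le C(1+E_++\varrho^{4/\epsilon})^{d/\alpha},\qquad n_4(-E)=0\ \text{ if }\ \tfrac12\varrho^2<\mathrm e^{-8\delta}S\,(E-C)_+^{\epsilon/2}/W^2.$$
By (13), uniformly in $\Lambda$,
$$N_\Lambda(E)\le C(1+E_+)^{d/\alpha},\qquad \ln N_\Lambda(-E)\le-(\mathrm e^{-8\delta}S-o(1))\frac{E^{\epsilon/2}}{W^2}\quad(E\to\infty).\tag{15}$$
Equation (14) with $f=0$ also shows that $N_\Lambda(E)\to\infty$ as $E\to\infty$, uniformly in $\Lambda$. By (6), $n_L(E)$ is bounded by a finite sum of translates of $n_4(E+C)$, so its second moment is bounded uniformly in $\Lambda$.

For the opposite tail bound, choose $f_0\ge0$ and $\varphi_0\ne0$ in $C_c^\infty$ with $\frac12\|f_0\|_2^2\le S+\delta$ and $\langle\varphi_0,(T-f_0)\varphi_0\rangle\le-\|\varphi_0\|^2$. Rescale them to a large binding energy $\lambda$, obtaining $f_\lambda$ and $\varphi_\lambda$, and set $f=-\mathrm e^{4\delta}f_\lambda/W$. For large $\Lambda$, Eq. (14) gives $n_4(-\lambda+C)\ge1$ on $\mathcal A+f$. The Cameron–Martin formula, restricted to $|\xi(f)|\le2\|f\|_2$, gives $\mathbb P(\mathcal A+f)\ge\frac12\exp(-\frac12\|f\|_2^2-2\|f\|_2)$. Thus
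$$\liminf_{\Lambda\to\infty}\ln N_\Lambda(-E)\ge-(\mathrm e^{8\delta}(S+\delta)+o(1))\,E^{\epsilon/2}/W^2.\tag{16}$$

We turn to analyticity. The generator of a uniform shift of the potential has a positive commutator with $H$, but it changes the probability measure by an amount that grows with the volume. We shall correct it so that it annihilates the constant function $\mathbf 1$.

Let $u_l$ be finitely many independent standard Gaussian variables. On their $L^2$ space put $P_l=-i(\partial_l-u_l/2)$. These operators are self-adjoint, with $i[P_j,u_l]=\delta_{jl}$ and $P_l\mathbf 1=iu_l/2$.

**Lemma 3.** *Let $G_l(u)$ be real functions with $\mathbb EG_l=0$ and $|G_l|\le a$, and let $\tau>0$. There is a Hermitian finite-rank operator $K$, whose range consists of polynomials, such that $D=a\sum_lP_l+K$ satisfies*
$$D\mathbf 1=0,\qquad i[D,u_l]\ge G_l-\tau\quad\text{for every }l.\tag{17}$$

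*Proof.* Put $P=\sum P_l$ and $K_*=-a(|P\mathbf 1\rangle\langle\mathbf 1|+|\mathbf 1\rangle\langle P\mathbf 1|)$. The first condition holds for $K=K_*+K'$, where $K'$ is any Hermitian finite-rank operator with range in the mean-zero polynomials.

Suppose that no $K'$ gives the second condition. The Hahn–Banach theorem then separates the resulting affine space of operator tuples from the open cone of strictly positive tuples. We obtain positive functionals $\omega_l$, not all zero, with
$$\sum_l\omega_l(i[K',u_l])=0\ \text{ for all }K',\qquad \sum_l\omega_l(a-G_l+\tau+i[K_*,u_l])\le0.\tag{18}$$
On compact operators $\omega_l=\mathrm{Tr}(\gamma_l\,\cdot)$, with $\gamma_l\ge0$ of trace class. For every bounded $A\ge0$ one has $\omega_l(A)\ge\mathrm{Tr}\,\gamma_lA$. Write $\gamma_l(u,u')=\sum_n\psi_{ln}(u)\overline{\psi_{ln}(u')}$ and $g_l=\sum_n|\psi_{ln}|^2$.

By (18), the kernel $\Theta(u,u')=\sum_l(u_l-u_l')\gamma_l(u,u')$ is orthogonal to all products of a mean-zero polynomial in $u$ and one in $u'$. It belongs to Gaussian $L^{3/2}$, and polynomials are dense in $L^3$. Hence $\Theta=f_1(u)+f_2(u')$.

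Average this identity over simultaneous translations of $u$ and $u'$ with a smooth, compactly supported probability density. Denote the averages by tildes. The $\tilde\gamma_l$ are continuous positive definite kernels with diagonals $\tilde g_l$. Setting $u=u'$ shows that $\tilde f_2=-\tilde f_1$. Thus $f=\tilde f_1$ satisfies, everywhere,
$$f(u)-f(u')=\sum_l(u_l-u_l')\tilde\gamma_l(u,u'),\qquad\partial_lf=\tilde g_l\ge0.\tag{19}$$
After subtracting a constant, $f$ is real.

On a coordinate line, the Cauchy–Schwarz inequality gives $(f(t)-f(s))^2\le(t-s)^2f'(t)f'(s)$. Either $f$ is constant there, or $f'>0$. In the latter case integrate
$$\frac{f'(x)}{(f(x)-f(s))^2}\ge\frac1{(x-s)^2f'(s)}$$
over $x>t$, where $t>s$. The result is $f(t)-f(s)\le(t-s)f'(s)$, so $f''\le0$. The same argument applied to $-f(-t)$ gives $f''\ge0$.

Hence $f$ is affine in each variable. Each $\partial_lf$ is then affine in each variable and nonnegative everywhere, so it is constant. Removing the averaging, we find constants $c_l$ with $g_l=c_l$ and $\Theta=\sum c_l(u_l-u_l')$. Consequently
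$$\omega_l(a-G_l)\ge c_l\,\mathbb E(a-G_l)=ac_l,\qquad\sum_l\omega_l(i[K_*,u_l])=i\,\mathrm{Tr}(K_*\Theta)=-a\sum_lc_l.$$
The second sum in (18) is therefore at least $\tau\sum\omega_l(1)>0$, a contradiction. ∎

Lemma 3 handles finitely many modes, whereas our estimates must be uniform in $\Lambda$. We therefore split the noise as $\xi=\eta+\sum_ju_j1_{C_j}$, where $u_j=\xi(1_{C_j})$ and $\eta$ is independent of the $u_j$. Then
$$V=W\rho_\Lambda*\eta+W\sum_ju_j\pi_j,\qquad\pi_j=\rho_\Lambda*1_{C_j}\ge0,\qquad\sum_j\pi_j=1.$$
Distances in $\mathbb Z^d$ will be taken in the maximum norm.

Let $F_j$ be the functional (9) evaluated at $W\rho_\Lambda*\eta$ on the torus $j+B$, with the same $e_*$ as in (14). By the Lipschitz bound and Lemma 1, $\mathbb EF_j\le CW<1/2$. Let $F_{j,k}$ be the conditional expectation of $F_j$ given the integrals of $\eta$ over the dyadic subcubes of side $2^{-k}$ of the unit cubes in $j+B$. Thus $F_{j,0}=\mathbb EF_j$ and $F_{j,k}\to F_j$.

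A function with zero mean on every cube of side $2^{1-k}$ satisfies $\|f\|_{H^{-\sigma}}\le C2^{-k\sigma}\|f\|_2$, by the fractional Poincaré inequality. So $F_{j,k}$ is $CW2^{-k\sigma}$-Lipschitz in the Gaussian variables added at step $k$.

Choose $c_1$ with $c_1\sum_{k\ge1}2^{-k\sigma/2}=1/2$. Let $b_{j,k}$ be the indicator that $k$ is the first index with $F_{j,k}-F_{j,k-1}>c_12^{-k\sigma/2}$, and put $b_j=\sum_kb_{j,k}\in\{0,1\}$. By concentration and by construction,
$$\mathbb Eb_{j,k}\le\exp(-c2^{k\sigma}/W^2),\qquad b_j=0\ \Rightarrow\ F_j<1.\tag{20}$$

Fix $\chi\in C_c^\infty(Q)$ equal to 1 on $[-1,1]^d$, so that $\chi^2\ge\pi_0$. Let $\kappa_l$ be the supremum of $\kappa_\chi$ on $l+[-1,1]^d$. These numbers are summable. Put
$$M=1+\sum_l\kappa_l,\qquad w_l=\kappa_l-M\delta_{l0},\qquad\text{so that}\quad\sum_l w_l=-1.$$
The number $M$ depends on neither $W$ nor $E$.

Fix a real $E$. Let $t_j$ be the indicator that $Wu_l\ge M+|E|+C$ for all $|l-j|\le2$, and let $q=\mathbb Et_j>0$. If $C$ is large enough, $b_j=0$ and $t_j=1$, then (14) applied to $\eta$ shows that $H-E\ge M$ on $C_c^\infty(j+Q)$. Set $\mu_l=\int\pi_l|\psi|^2$. Apply (6) to $H-E$ with the translates of $\chi$ and sum over these $j$:
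$$\sum_j(1-b_j)t_j\sum_lw_{l-j}\mu_l\ge-C\|\psi\|\,\|(H-E)\psi\|.\tag{21}$$
This extends by continuity from the core to the domain of $H$.

Now regard $H$ as an operator on $\mathcal H=L^2(\mathbb R^d)\otimes L^2(\mathbb P)$. Choose $R\ge2$, and then $\tau$, so that
$$\sum_{|l|>R}|w_l|+\tau(2R+1)^d\le q/4.$$
Apply Lemma 3 to the variables $u_l$, $|l-j|\le R$, with $a=\max|w_l|$. Call the resulting operator $K_j$ for $G_l=(t_j-q)w_{l-j}$, and $K_j^0$ for $G_l=0$. These are translates of two operators independent of $\Lambda$. Define also
$$K_{j,k}=-|b_{j,k}P_j\mathbf 1\rangle\langle\mathbf 1|-|\mathbf 1\rangle\langle b_{j,k}P_j\mathbf 1|.$$
This operator acts on the variables defining $F_{j,k}$ and on the $u_l$ with $|l-j|\le4$. It acts as the identity on the remaining independent variables. The local conjugate operator is
$$D_j=\frac1q\Big[a\sum_{|l-j|\le R}P_l+(1-b_j)K_j+b_jK_j^0\Big]+M\Big[b_jP_j+\sum_kK_{j,k}\Big].\tag{22}$$
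Each bracket annihilates $\mathbf 1$.

The component of $V(x)$ along the variables of $K_{j,k}$ is Gaussian. Its variance is at most $W^22^{kd}$, since $\|\rho_\Lambda\|_1=1$, and it vanishes for $|x-j|>5$. By Hölder's inequality and (20),
$$M\sum_{j,k}\|[K_{j,k},V(x)]\|\le CW\sum_k2^{kd/2}(\mathbb Eb_{j,k})^{1/4}\le W/4\tag{23}$$
for small $W$. This is the last smallness condition on $W$, and it does not involve $E$.

The operator $Y(x)=\sum_ji[D_j,V(x)]$ is thus bounded uniformly in $x$ and $\Lambda$. By (17) and (23), for $\psi\in\mathcal H$,
$$\frac{\langle\psi,Y\psi\rangle}W\ge\frac1q\,\mathbb E\sum_j(1-b_j)(t_j-q)\sum_lw_{l-j}\mu_l+M\,\mathbb E\sum_jb_j\mu_j-\frac12\|\psi\|^2.$$
The terms containing $t_j$ are estimated by (21). For the others, $\sum w_l=-1$ and $w_l\ge-M\delta_{l0}$ give
$$-\sum_j(1-b_j)\sum_lw_{l-j}\mu_l\ge\sum_l\mu_l-M\sum_jb_j\mu_j.$$
We arrive at a positive commutator estimate, uniform in the cutoff:
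$$\langle\psi,Y\psi\rangle\ge\tfrac12W\|\psi\|^2-C\|\psi\|\,\|(H-E)\psi\|.\tag{24}$$

To deform $H$, first take the finite sum $D=\sum_{|j|\le L}D_j=X+\mathcal K$. Here $X=\sum s_l(\eta)P_l$, where $s_l$ is a constant or a constant plus $Mb_l$, and $\mathcal K$ is bounded. The operator $D$ is self-adjoint and $\mathrm e^{i\theta D}\mathbf 1=\mathbf 1$. The terms of $X$ commute, and
$$\mathrm e^{i\theta sP}f(u)=f(u+\theta s)\,\mathrm e^{-\theta su/2-\theta^2s^2/4}.$$

Let $A$ be any of $(1-b_j)K_j$, $b_jK_j^0$, $K_{j,k}$, or the commutator of one of them with $V(x)$. Then $A=\Pi A\Pi$, where $\Pi$ projects onto polynomials of bounded degree in the $u_l$ on which $A$ acts. Moreover, $A$ commutes with $s_lP_l$ for every other $l$. For $K_{j,k}$ this holds because $l+B$ and $j+B$ are disjoint when $|l-j|>4$.

It follows that $A(\theta)=\mathrm e^{i\theta X}A\mathrm e^{-i\theta X}$ is entire, with norm at most $C\|A\|$ for $|\theta|\le1$. It involves only the noise within a fixed distance of $j$. The sums over $k$ converge by (20) and (23). In the same notation, the interaction picture gives
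$$\mathrm e^{i\theta D}Y(x)\mathrm e^{-i\theta D}=\sum_{n\ge0}i^n\!\!\int\limits_{0<\theta_1<\dots<\theta_n<\theta}\!\![\mathcal K(\theta_1),[\dots,[\mathcal K(\theta_n),Y(x;\theta)]\dots]],\tag{25}$$
where for the moment $Y$ is formed with the truncated $D$.

Each local term in a nonzero nested commutator must overlap one of those inside it. There are therefore at most $C^nn!$ choices of sites in order $n$, while the integration volume is $|\theta|^n/n!$. The series defines a bounded holomorphic function for $|\theta|<\theta_0$, uniformly in $x$, $L$ and $\Lambda$. Integrating it in $\theta$, we obtain for real $\theta$
$$\mathrm e^{i\theta D}H\mathrm e^{-i\theta D}=H_\theta,\qquad H_\theta=H+\theta Y+O(\theta^2),$$
with $H_\theta-H$ bounded and holomorphic. The identity is checked on products of $C_c^\infty$ functions and bounded random variables, which span a core.

Let $\iota f=f\otimes\mathbf 1$. Invariance of $\mathbf 1$ gives
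$$\mathbb E(H-z)^{-1}=\iota^*(H_\theta-z)^{-1}\iota\tag{26}$$
for real $\theta$, and hence for complex $\theta$ when $\operatorname{Im}z$ is large. For fixed $x$, each order of (25) is eventually independent of $L$. Thus $H_\theta-H$ converges strongly as $L\to\infty$, and (26) remains true with the full $Y$.

Take $\theta=-iy$ with small $y>0$. Let $z=E+z_1+iz_2$, with $|z_1|<Wy/8$ and $z_2>-Wy/8$. For $\|\psi\|=1$, taking the imaginary part of $\langle\psi,(H_\theta-z)\psi\rangle$ and using (24) gives
$$\|(H_\theta-z)\psi\|\ge z_2+y\big(\tfrac12W-C\|(H-E)\psi\|\big)-Cy^2.$$
Also $\|(H-E)\psi\|\le\|(H_\theta-z)\psi\|+Cy+|z_2|$. The same inequalities hold for the adjoint. For a sufficiently small $y$, independent of $\Lambda$, it follows that
$$\|(H_\theta-z)^{-1}\|\le4/(Wy)\tag{27}$$
throughout this half-strip. Equation (26) now continues the average Green function to the disc $|z-E|<Wy/8$.

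For the density of states a trace is needed. Since $d/\alpha<2$, Eq. (15) bounds the Hilbert–Schmidt norm
$$\|(H-i)^{-1}\iota1_{C_0}\|_{\rm HS}^2=\int\frac{dN_\Lambda(E')}{1+E'^2}\le C.$$
By (27), the same bound holds in the disc with $(H_\theta-z)^{-1}$ or its adjoint in place of $(H-i)^{-1}$. Hence
$$g(z)=\mathrm{Tr}\,[1_{C_0}\iota^*(H_\theta-z)^{-2}\iota1_{C_0}]\tag{28}$$
is holomorphic and uniformly bounded there.

For $\operatorname{Im}z>0$ one has $g(z)=\int(E'-z)^{-2}dN_\Lambda(E')$. Stieltjes inversion shows that $\nu_\Lambda$ exists and that $\nu_\Lambda'$ extends as $[g(z)-\overline{g(\bar z)}]/2\pi i$. The bound on $N_\Lambda$ in (15) then bounds $\nu_\Lambda$ itself. Being analytic and nonconstant, $N_\Lambda$ is strictly increasing. Its limits at $\pm\infty$ are uniform in $\Lambda$, so $E_c$ is unique and stays a bounded distance from $e_*$. This proves (a).

It remains to remove the cutoff. By Montel's theorem, every sequence $\Lambda\to\infty$ has a subsequence along which $N_\Lambda(E_c+\cdot)$ converges near the real axis. The limit is analytic and strictly increasing. Let $N_1,N_2$ be two such limits, obtained along sequences $\Lambda,\Lambda'$, possibly with different profiles $\rho,\rho'$. We show that $N_1=N_2$.

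Place a cube of side $L$ at the center of a torus of side $2L$, and split the potential as $v=v^<+v^>$ at momentum $\Lambda_0$. The multipliers of $v^>$ and $v'^>$ satisfy $|m|,|m'|\le W\Lambda_0^{-\sigma}$. Also $|m-m'|\to0$ as $\Lambda,\Lambda'\to\infty$. Apply Lemmas 1 and 2 to these multipliers. Since $\mathbb P(\mathcal G^c)\le2\exp(-c\Lambda_0^{2\sigma})$, Markov's inequality shows that $\mathcal G$ and the bounds
$$\|h-h'\|_\beta+|e-e'-s|\le\Lambda_0^{-d-2},\qquad\|v^<\|_\infty\le\Lambda_0^{d+1},\qquad\|v^<-v'^<\|_\infty\le\Lambda_0^{-1}$$
hold with probability tending to one. Here first $\Lambda,\Lambda'\to\infty$ and then $\Lambda_0\to\infty$.

The Rayleigh quotient of $T+v$ at $\mathrm e^h\varphi$ is
$$e+\frac{\mathcal E_h(\varphi)+\int v^<\mathrm e^{2h}|\varphi|^2}{\int \mathrm e^{2h}|\varphi|^2}.\tag{29}$$
Each fixed min–max value of the fraction, over $\varphi$ supported in the cube, is $O(\Lambda_0^{d+1})$. After $2\Lambda_0^{d+1}$ is added to $v^<$, all its terms are positive, so replacing $h$ by $h'$ changes it by a factor between $\mathrm e^{\pm4\|h-h'\|_\infty}$. Corresponding eigenvalues for the two cutoffs therefore differ by $s+O(\Lambda_0^{-1})$. Returning to the whole-space form costs at most $CL^{-\alpha}$.

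The counts $n_L$ are uniformly integrable. Thus (13) with $w=\sqrt L$ gives, for fixed $E$,
$$N_\Lambda(E_c+E)\le(1+CL^{-1/2})\,N_{\Lambda'}(E_c+E-s+CL^{-\alpha/2})+o(1).\tag{30}$$
The symmetric inequality holds with $-s$ in place of $s$.

Take a diagonal sequence with $L\to\infty$ along which $E_c-E_c'-s\to t\in[-\infty,\infty]$. Then $N_1(E)\le N_2(E+t)$ and $N_2(E)\le N_1(E-t)$. Since $N_1(0)=N_2(0)$, strict monotonicity forces $t=0$, and so $N_1=N_2$. This proves convergence and independence of $\rho$. The form (3) follows by scaling, which completes (b).

The limit satisfies (15) and (16). Neither the definition of $E_c$ nor the scale-invariant ratio $|E|^{\epsilon/2}/W^2$ involves $\delta$. Every sufficiently small $\delta$ is admissible after a change of the length unit. Letting $\delta\to0$ proves (c). ∎

For $\alpha=2$, $d=3$, Ref. 7 shows that the renormalized $N_\Lambda$ converge to the integrated density of states of the white-noise Hamiltonian. That function must agree with our limit up to a shift, and it is therefore real analytic on the whole axis. For small $\epsilon$, the theorem establishes in the model (1) the absence of real singularities and the form of the tail exponent found in Ref. 2.

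The energy $E_c$ is only a reference point, and nothing has been assumed about localization. Any mobility edge of the model is thus a regular point of $\nu$. Since Lemma 3 is nonconstructive, the proof gives no numerical width for the domain of analyticity. The explicit small-$\epsilon$ formulas of Ref. 2, including the displacement $\epsilon\ln(1/\epsilon)$ of the pole, are not proved here.
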